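\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[headings]{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\bF}{\mathbb F}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bC}{\mathbb C}
\newcommand{\ov}{\overline}
\newcommand{\cl}[1]{\langle #1\rangle}
\newcommand{\defstyle}[1]{\textbf{#1}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Char}{char}
\DeclareMathOperator{\divisor}{div}

\newtheorem{thmalpha}{Theorem}
\renewcommand{\thethmalpha}{\Alph{thmalpha}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
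\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[A Birational Anabelian Theorem for Open Homomorphisms]{A Birational Anabelian Theorem for Open Homomorphisms over General Ground Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Hom-form of Grothendieck's birational anabelian conjecture predicts that open homomorphisms between absolute Galois groups of function fields come from field embeddings. Mochizuki proved its relative version over sub-$p$-adic fields. We show that beyond dimension one the arithmetic of the ground field plays almost no role. Let $k$ be any field of characteristic $0$ that is neither algebraically closed nor real closed, or any field of characteristic $p$ whose absolute Galois group is not pro-$p$. Then every open homomorphism between the absolute Galois groups of two function fields over $k$, compatible with the projections to the Galois group of $k$, comes from a field embedding or factors through the Galois group of a curve. Over algebraically closed fields the same holds as soon as one nontrivial Kummer character has finitely ramified pullback.
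\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Birational anabelian geometry asks which maps between absolute Galois groups come from maps between the fields. For isomorphisms, no arithmetic is needed. Bogomolov's programme~\cite{bogomolov} recovers function fields of dimension $\geq 2$ over algebraically closed fields; it was carried out over $\ov{\bF}_p$ in \cite{bt-reconstruction,pop-bogomolov} and recently in general in \cite{openai-bp}. For open homomorphisms, the subject of Grothendieck's Hom-conjecture, the main results rest on the arithmetic of special ground fields. Mochizuki~\cite{mochizuki} treats function fields over a sub-$p$-adic field by $p$-adic Hodge theory (see also \cite{corry-pop}), number fields are treated in \cite{openai-uchida}, and Sa\"idi and Tamagawa~\cite{saidi-tamagawa} treat curves over finite fields under local conditions on the homomorphism. In general one must expect exceptions that come from curves: for algebraically closed $k$, the absolute Galois group of $k(t)$ is free of rank $|k|$ \cite{harbater,pop-covers}, so it surjects onto that of every function field over $k$. We prove that, over almost any ground field, curves are the only possible source of exceptions.

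Our notation follows \cite{luedtke}. By a function field $K|k$ we mean a finitely generated extension, and by its dimension the transcendence degree. We write $K^i$ for the perfect closure and $U_K=\Aut(\ov K|K)$ for the absolute Galois group. Homomorphisms of profinite groups are continuous, and they are called open if their image is. A homomorphism $\varphi\colon U_K\to U_L$ is \defstyle{geometric} if there is a field embedding $\sigma\colon\ov L\to\ov K$ with
$$g\circ\sigma=\sigma\circ\varphi(g)\qquad\text{for all }g\in U_K.$$
Then $\sigma(L)\subseteq K^i$, and we say that $\sigma$ induces $\varphi$. We say that $\varphi$ \defstyle{factors through a curve} if it factors through the surjection $U_K\to U_M$ for a one-dimensional function field $M|k$ that is algebraically closed in $K$.

\begin{thmalpha}\label{thm-A}
Let $k$ be a field. If $\Char(k)=0$, assume that $k$ is neither algebraically closed nor real closed. If $\Char(k)=p>0$, assume that $U_k$ is not a pro-$p$ group. Let $K|k$ and $L|k$ be function fields of positive dimension. Then every open homomorphism
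$$\varphi\colon U_K\longrightarrow U_L$$
over $U_k$ is geometric or factors through a curve. An embedding that induces $\varphi$ is unique, up to powers of Frobenius in positive characteristic.
\end{thmalpha}

The theorem applies for example to $\bQ^{\rm ab}$, to the solvable closure of $\bQ$, to $\bC((s))$, and to all finite, pseudo-finite and non-archimedean local fields. No local condition is imposed on $\varphi$. If $\varphi$ is injective on a single subgroup $\bZ_\ell^2\subseteq U_{K\ov k}$, then it cannot factor through a curve, because $U_{M\ov k}$ has cohomological dimension one. So such a $\varphi$ is geometric. The embedding need not be $k$-linear, since an automorphism of $k$ can act trivially on $U_k$, as $s\mapsto 2s$ does for $\bC((s))$. In Theorem~\ref{thm-two-fields} we allow two different ground fields.

The ground field serves only to produce one character with finite ramification. We therefore deduce Theorem~\ref{thm-A}, at the end of Section~\ref{sec-characters}, from the following statement in the setting of Bogomolov's programme.

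\begin{thmalpha}\label{thm-B}
Let $K|k$ and $L|\kappa$ be function fields over algebraically closed fields of characteristics different from a prime $\ell$, and let $\varphi\colon U_K\to U_L$ be open. Suppose that there are a one-dimensional function field $N|\kappa$ in $\ov L$ and a nonzero character $u\colon U_N\to\bQ_\ell$ whose pullback $\varphi^*u$ is finitely ramified. Then $\varphi$ is geometric or factors through a curve.
\end{thmalpha}

Here $\varphi^*u$ is a character of $U_{K_1}$ for a finite extension $K_1|K$, and we require that it ramify along only finitely many prime divisors of a variety with function field $K_1$. For geometric $\varphi$, the Kummer character of every nonconstant function has this property. The hypothesis also holds whenever $\varphi$ maps inertia groups into inertia groups (Remark~\ref{rmk-inertia}). We do not prove that it can be dropped, and we make no assertion about homomorphisms out of the Galois group of a curve.

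The proof builds on the theory of the group $G_{F|k}=\Aut(F|k)$ for algebraically closed fields $F|k$ of transcendence degree one, due to Rovinsky~\cite{rovinsky} and, in arbitrary characteristic, to L\"udtke~\cite{luedtke}. They recover a curve from its absolute Galois group together with $G_{F|k}$. The main new point is that in higher dimension the required elements of $G_{F|k}$ need not be given: they come from the lines in a plane (Lemma~\ref{lem-lines}). Several other ideas have precedents. The use of commuting elements to find valuations and pencils is due to Bogomolov and Tschinkel \cite{bt-commuting,bt-reconstruction}, and Lemma~\ref{lem-one-pencil} is an $\ell$-adic relative of the Castelnuovo--de Franchis theorem. Finiteness of ramification is also the central step of \cite{openai-bp}, where it is proved for isomorphisms by a different method. Our use of the cyclotomic action on inertia goes back to Nakamura~\cite{nakamura}. Passing from a multiplicative map to a map of fields, as we do in Section~\ref{sec-main}, was done by other arguments for injections in characteristic zero in \cite{bt-milnor} and for isomorphisms in \cite{cadoret-pirutka}.

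\section{Injectivity}\label{sec-injectivity}

We first settle uniqueness, and introduce the space of characters in which the whole argument takes place. Unless stated otherwise, the ground fields $k$ and $\kappa$ are algebraically closed of characteristic $\neq\ell$, and a generator of $\bZ_\ell(1)$ is fixed for each. In characteristic zero, a ``power of the characteristic'' means $1$, and $\Frob$ is the identity. In positive characteristic, negative powers are allowed.

\begin{thm}\label{thm-injectivity}
Let $K|k$ and $L|\kappa$ be function fields of positive dimension. Two embeddings $\ov L\to\ov K$ that induce the same open homomorphism $\varphi\colon U_K\to U_L$ differ by a power of $\Frob$. They map $\ov L\setminus\kappa$ into $\ov K\setminus k$.
\end{thm}

For a function field $K|k$ with algebraic closure $F$, put
$$H(K)=\Hom(U_K,\bQ_\ell),\qquad H(F)=\varinjlim H(K_1),$$
where $K_1$ runs through the finite extensions of $K$ in $F$. The transition maps are injective, and $H(F)$ depends only on $F|k$. We call its elements \defstyle{characters}. They have the following properties.
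\begin{enumerate}[label=(H\arabic*),leftmargin=1.5cm]
\item\label{H1} The group $G_{F|k}$ acts on $H(F)$ by $(\gamma f)(g)=f(\gamma^{-1}g\gamma)$. By restriction and corestriction, $H(F)^{U_K}=H(K)$.
\item\label{H2} Kummer theory gives a $G_{F|k}$-equivariant homomorphism $F^\times/k^\times\to H(F)$, written $x\mapsto[x]$. It is injective because the groups $K_1^\times/k^\times$ are free abelian.
\item\label{H3} An open homomorphism $\varphi\colon U_K\to U_L$ induces an injection $\varphi^*\colon H(\ov L)\to H(\ov K)$ with $g(\varphi^*f)=\varphi^*(\varphi(g)f)$ for $g\in U_K$. In particular, a $k$-embedding $F_0\to F$ of algebraically closed fields induces an injection $H(F_0)\to H(F)$.
\end{enumerate}
The map $\varphi^*$ is unchanged if we replace $K$ and $L$ by finite extensions $K_1$ and $L_1$ with $\varphi(U_{K_1})\subseteq U_{L_1}$. We refer to this as \defstyle{enlarging} $K$ and $L$.

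\begin{lem}\label{lem-unique}
Let $X,Y\in F\setminus k$ and $r,s\in\bQ_\ell^\times$ satisfy $r[X]=s[Y]$ and $r[X-1]=s[Y-1]$. Then $q=r/s$ is a power of the characteristic, and $Y=X^q$.
\end{lem}

\begin{proof}
If $\gamma\in G_{F|k}$ fixes $[X]$ and $[X-1]$, then $\gamma X=aX$ and $\gamma X-1=b(X-1)$ with $a,b\in k^\times$, so $\gamma X=X$. The stabiliser of the two characters is therefore $\Aut(F|k(X))$, whose fixed field is $k(X)^i$. Thus $k(X)^i=k(Y)^i$, which means that $k(Y)=k(X^q)$ for a power $q$ of the characteristic \cite[Lemma~3.2, Proposition~3.5]{luedtke}. Replacing $(X,r)$ by $(X^q,r/q)$, we may assume $k(X)=k(Y)$. Evaluation on inertia groups then gives
$$r\divisor(X)=s\divisor(Y),\qquad r\divisor(X-1)=s\divisor(Y-1).$$
The only point common to the two supports is the pole of $X$, and likewise of $Y$. It follows that $r=s$, and that $X$ and $Y$ take each of the values $0,1,\infty$ at the same point. Hence $X=Y$.
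\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-injectivity}]
If $\sigma$ induces $\varphi$, then $\varphi^*[x]=r[\sigma x]$ for all $x\in\ov L^\times$, where $r\in\bZ_\ell^\times$ compares the chosen generators of $\bZ_\ell(1)$. For $x\notin\kappa$ the left side is nonzero, so $\sigma x\notin k$. Let $\sigma'$ be a second such embedding, with unit $r'$. By Lemma~\ref{lem-unique}, $q=r/r'$ is a power of the characteristic and $\sigma'x=(\sigma x)^q$ for all $x\notin\kappa$. These elements generate $\ov L$.
\end{proof}

\section{Finitely Ramified Characters}\label{sec-characters}

We relate characters to one-dimensional subfields and to semi-abelian varieties. We then use an elliptic curve to deduce Theorem~\ref{thm-A} from Theorem~\ref{thm-B}.

A \defstyle{pencil} in $\ov K$ is an algebraically closed subfield of transcendence degree one over $k$.

\begin{lem}\label{lem-pencils}
Let $F$ be a pencil in $\ov K$, and put $M=F\cap K$.
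\begin{enumerate}[label=(\alph*),leftmargin=1.5cm]
\item If $F'\neq F$ is another pencil, then $H(F)\cap H(F')=0$.
\item If $F$ is stable under $U_K$, then $\ov M=F$ and $U_K\to U_M$ is surjective. This part holds for an arbitrary ground field $k$.
\item If $H(F)\cap H(K)\neq0$, then $F$ is stable under $U_K$ and $H(F)\cap H(K)=H(M)$.
\end{enumerate}
\end{lem}

\begin{proof}
Distinct pencils are linearly disjoint over $k$. For one-dimensional function fields $M_1\subseteq F$ and $M_2\subseteq F'$, the map $U_{M_1M_2}\to U_{M_1}\times U_{M_2}$ is therefore surjective, which gives (a). In (b), the image of $U_K$ in $\Aut(F)$ is compact with fixed field $F\cap K^i=M^i$, so the claim is Galois theory. In (c), a nonzero element of $H(F)\cap H(K)$ lies in $H(gF)$ for all $g\in U_K$. Hence $gF=F$ by (a), and we conclude by (b) and \ref{H1}.
\end{proof}

A \defstyle{model} of $K|k$ is a smooth variety $V$ with function field $K$. For a prime divisor $D$ of $V$ we choose an extension of its valuation to $\ov K$, and we denote the inertia and decomposition groups by $T_D\subseteq Z_D\subseteq U_K$. A character $f\in H(K)$ is ramified at $D$ if $f(T_D)\neq0$. Given a one-dimensional function field $M\subseteq K$, we call $D$ \defstyle{horizontal} for $M$ if its valuation is trivial on $M$. Otherwise $D$ is \defstyle{vertical}, and it lies over a point of the complete smooth curve of $M$. We use the following standard facts.
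\begin{enumerate}[label=(D\arabic*),leftmargin=1.5cm]
\item\label{D1} The image of $T_D$ in a pro-$\ell$ quotient of $Z_D$ is central, since $k$ contains the roots of unity.
\item\label{D2} If $D$ is horizontal, then $T_D$ has trivial image and $Z_D$ has open image in $U_M$.
\item\label{D3} If $D$ lies over the point $P$, then $f\in H(M)$ is ramified at $D$ exactly when it is ramified at $P$. If it is unramified, then $f(Z_D)=0$, since $Z_P=T_P$.
\item\label{D4} A morphism from $V$ with image of dimension $\geq2$ contracts only finitely many prime divisors to points. In particular, only finitely many prime divisors are vertical for both of two algebraically independent subfields $M$ and $M'$.
\end{enumerate}

\begin{defi}
A character $f\in H(K)$ is \defstyle{finitely ramified} if it is ramified at only finitely many prime divisors of a model of $K$.
\end{defi}

This does not depend on the model and is unaffected by enlarging $K$, so it makes sense for elements of $H(\ov K)$. By purity of the branch locus, it means that $f$ factors through the fundamental group of some model.

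Let $A$ be a semi-abelian variety over $k$ with Tate module $T_\ell A$, and put $V_\ell A=T_\ell A\otimes\bQ_\ell$. The action on the $\ell$-power division points of $\alpha\in A(K)$ defines a homomorphism $\delta_\alpha\colon U_K\to T_\ell A$. For a linear form $\xi$ on $V_\ell A$ we put $\alpha^*\xi=\xi\circ\delta_\alpha$. The resulting map $A(\ov K)\to H(\ov K)$, $\alpha\mapsto\alpha^*\xi$, is additive and $G_{\ov K|k}$-equivariant, and it vanishes on the group $A(k)$ of constant points.

\begin{lem}\label{lem-albanese}
\begin{enumerate}[label=(\alph*),leftmargin=1.5cm]
\item If $\beta\in A(\ov K)$ is nonconstant, there is a nonzero semi-abelian subvariety $B\subseteq A$ such that every $\xi$ with $\beta^*\xi=0$ vanishes on $V_\ell B$. In particular, if $A$ is an elliptic curve and $\xi\neq0$, then $\beta^*\xi\neq0$.
\item Let $f_1,\dots,f_n\in H(\ov K)$ be finitely ramified. There are a semi-abelian variety $A$, a point $\alpha\in A(\ov K)$ and linear forms $\xi_i$ with $f_i=\alpha^*\xi_i$, with the following property: a point $\beta$ of $A$ over any function field over $k$ is constant if $\beta^*\xi_i=0$ for all $i$.
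\end{enumerate}
\end{lem}

\begin{proof}
If $V$ is a dense open subset of a smooth projective variety, the morphism $V\to A_V$ to its semi-abelian Albanese variety induces an isomorphism
\begin{equation}\label{eq-albanese}
\Hom(V_\ell A_V,\bQ_\ell)\cong\Hom(\pi_1(V),\bQ_\ell),
\end{equation}
see \cite[Proposition~4.1 and Corollary~4.2]{spiess-szamuely}.

For (a), enlarge $K$ so that $\beta$ comes from a morphism $V\to A$ on a model. Choose a smooth locally closed curve $C\subseteq V$ on which this morphism is nonconstant, and let $B\neq0$ be the image of $A_C\to A$. If $\beta^*\xi=0$, then $\xi$ vanishes on the image of $\pi_1(V)$, hence on that of $\pi_1(C)$. By \eqref{eq-albanese} the latter spans $V_\ell B$.

For (b), de Jong's theorem~\cite{dejong} allows us to enlarge $K$ so that it has a projective model and $f_i\in H(K)$. Applying \eqref{eq-albanese} to a small open subset of this model, we find $A$, $\alpha$ and $\xi_i$ with $f_i=\alpha^*\xi_i$. Divide $A$ by the largest semi-abelian subvariety on whose Tate module all $\xi_i$ vanish. The quotient has no nonzero subvariety of this kind, so (a) gives the required property.
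\end{proof}

\begin{rmk}\label{rmk-inertia}
Let $\dim(L|\kappa)\geq1$, and suppose that the open homomorphism $\varphi\colon U_K\to U_L$ maps every $T_D$ into the inertia group of a valuation of $\ov L$ with residue characteristic $\neq\ell$. Let $A$ be the elliptic curve over $\kappa$ with $j$-invariant $0$, and let $\beta\in A(\ov L)$ be nonconstant. Since $A$ has good reduction at every valuation, $\delta_\beta$ vanishes on these inertia groups. So for $\xi\neq0$ the character $u=\beta^*\xi$ of $U_{\kappa(\beta)}$ satisfies the hypothesis of Theorem~\ref{thm-B}. Hence an open homomorphism that does not factor through a curve is geometric if and only if it respects inertia in this sense.
\end{rmk}

For the rest of this section the ground fields are arbitrary.

\begin{lem}\label{lem-elliptic}
Let $\kappa$ be a field of characteristic $\neq\ell$, and let $S\subseteq U_\kappa$ be an infinite closed pro-$\ell$ subgroup. After replacing $S$ by an open subgroup, there is an elliptic curve $A$ over the fixed field $\lambda=\ov\kappa^S$ such that $S$ has infinite image in $\PGL(T_\ell A)$.
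\end{lem}

\begin{proof}
We first choose $a\in\lambda^\times$ such that the degree $d_n$ of $\lambda(\mu_{\ell^n},a^{1/\ell^n})$ over $\lambda$ tends to infinity. If $\lambda(\mu_{\ell^\infty})|\lambda$ is infinite, take $a=1$. Otherwise shrink $S$ so that $\mu_{\ell^\infty}\subseteq\lambda$. As $S\neq1$, there is an $a$ that is not an $\ell$th power, and then $d_n=\ell^n$.

Consider the Tate curve over $\lambda((t))$ with parameter $at^{\ell^n}$. Its $\ell^n$-torsion is generated by $\mu_{\ell^n}$ and $a^{1/\ell^n}t$. It is therefore the base change of a finite \'etale group scheme $\mathcal M$ over $\lambda$, on which $S$ acts through a group of order $d_n$ of matrices $\left(\begin{smallmatrix}*&*\\0&1\end{smallmatrix}\right)$. This group contains no nontrivial scalar.

A field whose absolute Galois group is pro-$\ell$ is existentially closed in its field of Laurent series \cite{colliot-thelene,jarden}. The Weierstrass curves $A$ together with an isomorphism $A[\ell^n]\cong\mathcal M$ form a $\lambda$-scheme of finite type. It has a point over $\lambda((t))$, hence one over $\lambda$. For the corresponding curve $A$, the image of $S$ in $\PGL(T_\ell A)$ has order at least $d_n$. The finite subgroups of $\PGL(2,\bZ_\ell)$ have bounded order, so the image is infinite when $n$ is large.
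\end{proof}

\begin{thm}\label{thm-two-fields}
Let $K|k$ and $L|\kappa$ be function fields of positive dimension over arbitrary fields of characteristics $\neq\ell$. Let $\varphi\colon U_K\to U_L$ map $U_{K\ov k}$ onto an open subgroup of $U_{L\ov\kappa}$, and suppose that the image of $U_K$ in $U_\kappa$ contains an infinite closed pro-$\ell$ subgroup. Then $\varphi$ is geometric or factors through a curve. An embedding that induces $\varphi$ is unique up to powers of $\Frob$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm-B} $\Rightarrow$ Theorem~\ref{thm-two-fields}]
Let $\varphi_0\colon U_{K\ov k}\to U_{L\ov\kappa}$ be the restriction of $\varphi$. Uniqueness follows from Theorem~\ref{thm-injectivity} for $\varphi_0$.

We verify the hypothesis of Theorem~\ref{thm-B} for $\varphi_0$. Apply Lemma~\ref{lem-elliptic} to a subgroup $S$ of the image of $U_K$. The resulting curve $A$ is defined over a finite extension $\kappa_1\subseteq\lambda$ of $\kappa$. Choose $\beta\in A(\ov L)\setminus A(\ov\kappa)$, and a finite extension $K_1|K$ such that $\varphi(U_{K_1})$ fixes $\kappa_1$ and $\beta$. Put $G=U_{K_1}$ and $\Delta=U_{K_1\ov k}$. Then $G/\Delta$ acts on $V_\ell A$ through $\varphi$, and no open subgroup acts by scalars. The homomorphism $\delta=\delta_\beta\circ\varphi\colon\Delta\to T_\ell A$ satisfies
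$$\delta(ghg^{-1})=g\cdot\delta(h)\qquad(g\in G,\ h\in\Delta).$$
Let $\chi\colon G/\Delta\to\bZ_\ell^\times$ be the cyclotomic character. The vectors on which some open subgroup of $G$ acts through $\chi$ form a subspace $W\subseteq V_\ell A$. It is a proper subspace, since no open subgroup acts by scalars.

Let $D$ be a prime divisor of a model of $K_1\ov k|\ov k$, and let $Z\subseteq G$ be the stabiliser of the chosen extension of its valuation to $\ov K$. The model and $D$ are defined over a finite extension of $k$, and $\Delta$ acts transitively on the extensions of the valuation. Thus $Z\Delta$ is open in $G$. The group $Z$ acts through $\chi$ on the maximal pro-$\ell$ quotient $\bZ_\ell(1)$ of $T_D$. It follows that $\delta(T_D)\subseteq W$. Choose a linear form $\xi\neq0$ that vanishes on $W$. Then $u=\beta^*\xi$ is a nonzero character of $U_{\ov\kappa(\beta)}$ by Lemma~\ref{lem-albanese}(a), and $\varphi_0^*u=\xi\circ\delta$ is unramified at every $D$. So Theorem~\ref{thm-B} applies to $\varphi_0$.

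Suppose that $\varphi_0$ is induced by $\sigma$, and let $g\in U_K$. The embedding $g\circ\sigma\circ\varphi(g)^{-1}$ also induces $\varphi_0$, so it equals $\Frob^n\circ\,\sigma$ for some $n$. Choose $x\in\ov L\setminus\ov\kappa$, and $m\geq1$ such that $g^m$ fixes $\sigma x$ and $\varphi(g)^m$ fixes $x$. Then $\Frob^{mn}$ fixes the element $\sigma x\notin\ov k$. Hence $\Frob^n$ is the identity, and $\sigma$ induces $\varphi$.

Suppose that $\varphi_0$ factors through a curve, and let $F\subseteq\ov K$ be the algebraic closure of its function field. Then $\varphi$ is trivial on the elements of $U_K$ that fix $F$ pointwise, and $\varphi_0^*H(\ov L)\subseteq H(F)$. The nonzero space $\varphi_0^*H(\ov L)$ is stable under conjugation by $U_K$. By Lemma~\ref{lem-pencils}(a), so is $F$. By Lemma~\ref{lem-pencils}(b), $\varphi$ factors through $U_{F\cap K}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-two-fields} $\Rightarrow$ Theorem~\ref{thm-A}]
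Since $\varphi$ is a homomorphism over $U_k$, we have $\varphi(U_{K\ov k})=\varphi(U_K)\cap U_{L\ov k}$, which is open in $U_{L\ov k}$. By the Artin--Schreier theorem, $U_k$ is torsion-free in positive characteristic, and $U_{k(\sqrt{-1})}$ is torsion-free in characteristic zero. The assumption on $k$ therefore gives a prime $\ell\neq\Char(k)$ for which $U_k$ has an infinite $\ell$-Sylow subgroup. The image of $U_K$ in $U_k$ is open, so it has one as well.
\end{proof}

\section{Detecting Pencils}\label{sec-pencils}

From now on $k$ and $\kappa$ are again algebraically closed, and $\varphi\colon U_K\to U_L$ is open. Call a pencil $E\subseteq\ov L$ \defstyle{good} if $\varphi^*H(E)\subseteq H(F)$ for a pencil $F\subseteq\ov K$. By Lemma~\ref{lem-pencils}(a), this $F$ is unique. This section proves the following result.

\begin{prop}\label{prop-good}
Under the hypothesis of Theorem~\ref{thm-B}, every pencil in $\ov L$ is good.
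\end{prop}

Let $N\subseteq\ov L$ be a one-dimensional function field, and enlarge $K$ and $L$ so that $N\subseteq L$. The image of $U_K$ in $U_N$ is open, so it is the absolute Galois group of a one-dimensional function field over $\kappa$. By Tsen's theorem and Kummer theory, its maximal pro-$\ell$ quotient $\Pi$ is a free pro-$\ell$ group of infinite rank. We write
$$\psi_N\colon U_K\longrightarrow\Pi$$
for the resulting surjection. Every character in $\varphi^*H(N)$ factors through it.

Closed subgroups of $\Pi$ are free. Hence a closed subgroup with nontrivial centre is isomorphic to $\bZ_\ell$, and a nontrivial closed normal subgroup of $\Pi$ is non-abelian. By \ref{D1},
\begin{equation}\label{eq-cyclic}
\psi_N(T_D)\neq1\quad\Longrightarrow\quad\psi_N(Z_D)\cong\bZ_\ell.
\end{equation}

\begin{lem}\label{lem-fibres}
Let $M$ be a one-dimensional function field that is algebraically closed in $K$, and let $V$ be a model of $K$. If $\psi_N(T_D)\neq1$ for infinitely many prime divisors $D$ of $V$ that are vertical for $M$, then $\psi_N$ factors through $U_M$.
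\end{lem}

\begin{proof}
Let $R$ be the kernel of $U_K\to U_M$, and suppose $\psi_N(R)\neq1$. This group is normal in $\Pi$, hence non-abelian. Choose a finite quotient $\Gamma=\Gal(K_1|K)$ of $\Pi$ in which $R$ has non-abelian image. Let $M_1$ be the algebraic closure of $M$ in $K_1$. After shrinking $V$, which removes finitely many prime divisors, its normalisation $V_1$ in $K_1$ is \'etale over $V$ and maps to the curve $C_1$ of $M_1$. The generic fibre of $V_1\to C_1$ is geometrically irreducible, so all but finitely many closed fibres are irreducible. The group $R$ acts trivially on $C_1$ and thus stabilises each of them. Therefore, for all but finitely many vertical $D$, the image of $Z_D$ in $\Gamma$ contains that of $R$. For these $D$ we have $\psi_N(T_D)=1$ by \eqref{eq-cyclic}, contrary to the assumption.
\end{proof}

\begin{lem}\label{lem-one-pencil}
If $E\subseteq\ov L$ is a pencil and $\varphi^*u$ is finitely ramified for some nonzero $u\in H(E)$, then $E$ is good.
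\end{lem}

\begin{proof}
Write $\varphi^*u=\alpha^*\xi$ with $\alpha\in A(\ov K)$ as in Lemma~\ref{lem-albanese}(b). The point $\alpha$ is nonconstant. Let $N\subseteq E$ be any one-dimensional function field with $u\in H(N)$. Enlarge $K$ and $L$ so that $N\subseteq L$ and $\alpha$ is given by a morphism $V\to A$ on a model of $K$. Then $\varphi^*u$ is unramified on $V$.

Let $\Sigma$ be the set of prime divisors $D$ of $V$ with $\psi_N(T_D)\neq1$. It is infinite. Otherwise $\Pi$ would be a quotient of $\pi_1(V')$ for an open subset $V'\subseteq V$, by purity, whereas $H^1(V',\bZ/\ell)$ is finite.

For $D\in\Sigma$, the group $\psi_N(T_D)$ has finite index in $\psi_N(Z_D)$ by \eqref{eq-cyclic}. Since $\varphi^*u$ vanishes on $T_D$, it vanishes on $Z_D$. This says that $(\alpha|_D)^*\xi=0$, so $\alpha$ contracts $D$ to a point. By \ref{D4}, the image of $V\to A$ is a curve. Thus $F=\ov{k(\alpha)}$ is a pencil, and all $D\in\Sigma$ are vertical for $M=F\cap K$. Lemma~\ref{lem-fibres} gives $\varphi^*H(N)\subseteq H(M)\subseteq H(F)$. As $F$ does not depend on $N$, the pencil $E$ is good.
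\end{proof}

To pass from one pencil to all of them, we use the theorem on commuting pairs of Bogomolov--Tschinkel~\cite{bt-commuting} and Topaz~\cite{topaz}. The following form is also recalled in \cite[\S3.2]{openai-bp}.

\begin{thm}\label{thm-pairs}
Let $L$ be a field, and let $\eta,\eta'\colon L^\times\to\bZ_\ell$ be homomorphisms with
$$\eta(z)\,\eta'(1-z)=\eta(1-z)\,\eta'(z)\qquad\text{for all }z\in L\setminus\{0,1\}.$$
Then there are a valuation $w$ of $L$ and a pair $(b,b')\in\bZ_\ell^2\setminus\{(0,0)\}$ such that $\eta$ and $\eta'$ vanish on the principal units of $w$, and $b\eta+b'\eta'$ vanishes on all units of $w$. \qed
\end{thm}

\begin{proof}[Proof of Proposition~\ref{prop-good}]
By Lemma~\ref{lem-one-pencil} there is a good pencil $E$, say $\varphi^*H(E)\subseteq H(F)$. Let $E'$ be another pencil. We may assume $\varphi^*H(E')\not\subseteq H(F)$. Let $\kappa_0$ be the algebraic closure of the prime field in $\kappa$. Choose an elliptic curve $A$ over $\kappa_0$, a point $\beta\in A(E')\setminus A(\kappa)$ and a nonzero linear form $\xi\colon T_\ell A\to\bZ_\ell$. Then $u=\beta^*\xi\in H(E')$ is nonzero. By Lemma~\ref{lem-one-pencil} it suffices to show that $\varphi^*u$ is finitely ramified.

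Choose a function field $N\subseteq E'$ containing $\kappa(\beta)$ with $\varphi^*H(N)\not\subseteq H(F)$, and choose $x\in E\setminus\kappa$. Enlarge $K$ and $L$ so that $N(x)\subseteq L$. By Lemma~\ref{lem-pencils}, $M=F\cap K$ is one-dimensional and $\varphi^*[x-a]\in H(M)$ for all $a\in\kappa$. Fix a model of $K$. Since $\psi_N$ does not factor through $U_M$, Lemma~\ref{lem-fibres} shows that $\varphi^*u$ is ramified at only finitely many divisors that are vertical for $M$. We show that it is unramified at every horizontal divisor $D$.

For $g\in U_K$ define $\eta_g\colon L^\times\to\bZ_\ell$ by $\eta_g(z)=[z](\varphi(g))$. The homomorphism
$$U_K\longrightarrow\prod_{a\in\kappa}\bZ_\ell,\qquad g\longmapsto\bigl(\eta_g(x-a)\bigr)_a$$
has open image and factors through $U_M$. By \ref{D2}, it is trivial on $T_D$ and maps $Z_D$ onto an open subgroup. As $\kappa_0$ is countable, we can choose $s\in Z_D$ such that the values $\eta_s(x-a)$ for $a\in\kappa_0$ are pairwise distinct.

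Let $t\in T_D$. For $z\in L\setminus\kappa$, the images of $s$ and $t$ in the maximal pro-$\ell$ quotient of $U_{\kappa(z)}$ commute by \ref{D1}. This quotient is free, so they generate a procyclic group, and $\eta_s,\eta_t$ are linearly dependent on $\kappa(z)^\times$. Theorem~\ref{thm-pairs} therefore applies to $(\eta_s,\eta_t)$ and provides $w$ and $(b,b')$.

The valuation $w$ is trivial on $\kappa_0$. Otherwise choose $c\in\kappa_0^\times$ with $w(c)>0$, and $a\in\{0,1\}$ with $w(x-a)\leq0$. Then $(x-a-c)/(x-a)$ is a principal unit on which $\eta_s$ does not vanish, a contradiction. It follows that the values $w(x-a)$ for $a\in\kappa_0$ agree with at most one exception. So $(x-a)/(x-a')$ is a unit for some $a\neq a'$ in $\kappa_0$. On this unit $\eta_t$ vanishes and $\eta_s$ does not. Hence $b=0$, and $\eta_t$ vanishes on all units of $w$.

Modulo $\ell^n$, the character $u$ is the Kummer character of a function $z_n\in\kappa_0(\beta)\cong\kappa_0(A)$ whose divisor on $A$ is divisible by $\ell^n$. The restriction of $w$ to $\kappa_0(\beta)$ is trivial or belongs to a point of $A$. So $z_n$ is the product of a unit and an $\ell^n$th power, and
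$$u(\varphi(t))\equiv\eta_t(z_n)\equiv0\pmod{\ell^n}.$$
As $n$ is arbitrary, $\varphi^*u$ vanishes on $T_D$.
\end{proof}

\section{Detecting Coordinates}\label{sec-coordinates}

We next recognise the families of characters $[X-a]$ in a pencil by their symmetries under $G_{F|k}$. Let $\Aff(\kappa)$ be the group of maps $a\mapsto ca+b$ with $c\in\kappa^\times$ and $b\in\kappa$. The fields $k$ and $\kappa$ are not assumed to have the same characteristic.

\begin{prop}\label{prop-coordinate}
Let $M|k$ be a one-dimensional function field with algebraic closure $F$. Let $(f_a)_{a\in\kappa}$ be a linearly independent family of finitely ramified characters in $H(M)$. Suppose that for every $h\in\Aff(\kappa)$ there is a $\gamma\in G_{F|k}$ with $\gamma f_a=f_{h(a)}$ for all $a$. Then there are $X\in F\setminus k$, $r\in\bQ_\ell^\times$ and a field embedding $\rho\colon\kappa\to k$ such that
$$f_a=r\,[X-\rho(a)]\qquad\text{for all }a\in\kappa.$$
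\end{prop}

\begin{lem}\label{lem-compact}
The subgroup $U\subseteq G_{F|k}$ of elements that fix every $f_a$ is compact and open.
\end{lem}

\begin{proof}
It contains $U_M$, so it is open and closed. Apply Lemma~\ref{lem-albanese}(b) to three of the $f_a$ and write them as $\alpha^*\xi_i$ with $\alpha\in A(F)$. Let $C\subseteq A$ be the closed irreducible curve with generic point $\alpha$. For $\gamma\in U$ we have $(\gamma\alpha-\alpha)^*\xi_i=0$ for all $i$, so $\gamma\alpha-\alpha\in A(k)$. Translation by this point preserves $C$, because $\gamma\alpha$ is also a generic point of $C$.

Only finitely many translations preserve $C$. Otherwise $C$ would be a translate of a one-dimensional semi-abelian subvariety $B$, and the characters $\alpha^*\xi_i$ would span a space of dimension at most $\dim V_\ell B\leq2$. Thus the orbit $U\alpha$ is finite. The stabiliser of $\alpha$ in $G_{F|k}$ is the compact group $U_{k(\alpha)}$, so $U$ is compact.
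\end{proof}

We use two results of \cite{luedtke}. Every compact open subgroup of $G_{F|k}$ has the form $U_{M_0}$ for a one-dimensional function field $M_0\subseteq F$ \cite[Theorem~3.3]{luedtke}. Moreover, $\Aut(M_0|k)$ is the kernel of a homomorphism $\Aut(M_0^i|k)\to\bZ$ \cite[Lemma~3.7]{luedtke}. The test for rationality below follows \cite[\S4]{luedtke}.

\begin{proof}[Proof of Proposition~\ref{prop-coordinate}]
By Lemma~\ref{lem-compact} we can write $U=U_{M_0}$, and then $f_a\in H(M_0)$ by \ref{H1}. The elements of $G_{F|k}$ that permute the $f_a$ by an affine map form a group in which $U$ is normal with quotient $\Aff(\kappa)$. This quotient acts faithfully on $F^U=M_0^i$.

The group $\Aff(\kappa)$ is generated by the stabilisers of points, which are isomorphic to the divisible group $\kappa^\times$. So it has no nonzero homomorphism to $\bZ$ and no proper subgroup of finite index. In particular it embeds into $\Aut(M_0|k)$ and is not virtually abelian. The automorphism group of a curve of positive genus is virtually abelian, so $M_0$ is rational. The Zariski closure of $\Aff(\kappa)$ in $\PGL(2,k)$ is connected and solvable, and thus fixes a point of the projective line. Choose a coordinate $X$ of $M_0$ with its pole at that point. We obtain an injective homomorphism $\Aff(\kappa)\to\Aff(k)$, $h\mapsto\tilde h$, such that $h$ sends $[X-b]$ to $[X-\tilde h(b)]$.

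The characters $[X-b]$ with $b\in k$ form a basis of the finitely ramified characters of $k(X)$. Write $f_0=\sum r_b[X-b]$. The stabiliser of $0$ in $\Aff(\kappa)$ permutes the finitely many $b$ with $r_b\neq0$. Being divisible, it fixes each of them. A nontrivial affine map has at most one fixed point, so the sum has a single term. By transitivity we get
$$f_a=r\,[X-\rho(a)]$$
for some $r\in\bQ_\ell^\times$ and an injective map $\rho\colon\kappa\to k$ with $\rho\circ h=\tilde h\circ\rho$ for all $h$.

After an affine change of $X$ we have $\rho(0)=0$ and $\rho(1)=1$. If $h(a)=ca$, then $\tilde h$ fixes $0$ and maps $1$ to $\rho(c)$, so $\rho(ca)=\rho(c)\rho(a)$. If $h(a)=a+b$, then $h$ is a commutator, so $\tilde h$ is a translation and $\rho(a+b)=\rho(a)+\rho(b)$.
\end{proof}

\section{Proof of Main Theorem}\label{sec-main}

We now prove Theorem~\ref{thm-B}. For $x\in\ov L^\times$ put $\cl x=\varphi^*[x]$. If $x\notin\kappa$, Proposition~\ref{prop-good} gives a unique pencil $F_x\subseteq\ov K$ with
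$$\varphi^*H\bigl(\ov{\kappa(x)}\bigr)\subseteq H(F_x).$$
It is the only pencil with $\cl x\in H(F_x)$. The characters $\cl{x-a}$ for $a\in\kappa$ are linearly independent by \ref{H3}. If $x\in L\setminus\kappa$, then by Lemma~\ref{lem-pencils} they lie in $H(M_x)$ for the one-dimensional function field $M_x=F_x\cap K$.

\begin{lem}\label{lem-degenerate}
If all $F_x$ are equal, then $\varphi$ factors through a curve.
\end{lem}

\begin{proof}
Let $F$ be the common pencil and $M=F\cap K$. An element $g$ of the kernel of $U_K\to U_M$ acts trivially on $H(F)$. By \ref{H2} and \ref{H3}, we get $\varphi(g)x/x\in\kappa^\times$ for all $x\in\ov L^\times$. For $x\notin\kappa$, applying this to $x$ and $x-1$ gives $\varphi(g)x=x$. Hence $\varphi(g)=1$.
\end{proof}

Assume from now on that the $F_x$ are not all equal. Let $x,y\notin\kappa$. The relation $\cl{x/y}=\cl x-\cl y$ and Lemma~\ref{lem-pencils}(a) have two consequences. If $F_x\neq F_y$, then $F_{x/y}$ differs from both. If $F_x=F_y$ and $x/y\notin\kappa$, then $F_{x/y}=F_x$.

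\begin{lem}\label{lem-finite}
Every character $\cl x$ is finitely ramified.
\end{lem}

\begin{proof}
Let $x\notin\kappa$. Choose $y$ with $F_y\neq F_x$, and enlarge $K$ and $L$ so that $x,y\in L$. If $\cl x$ is ramified at a prime divisor of a model of $K$, then so is $\cl y$ or $\cl{x/y}$. By \ref{D2}, the divisor is vertical for $M_x$ and also for $M_y$ or $M_{x/y}$. By \ref{D4} there are only finitely many such divisors.
\end{proof}

The next lemma attaches an isomorphism of pencils to almost every line $x=cy$.

\begin{lem}\label{lem-lines}
Let $F_x\neq F_y$. For all but finitely many $c\in\kappa^\times$ there is a $k$-isomorphism $\theta_c\colon F_x\to F_y$ with
$$\theta_c\cl{x-a}=\cl{cy-a}\qquad\text{for all }a\in\kappa.$$
\end{lem}

\begin{proof}
Enlarge $K$ and $L$ so that $x,y\in L$, and fix a model $V$ of $K$. Let $C$ be the complete smooth curve of $M_{x/y}$. By \ref{D4} there is a finite set $\Sigma\subseteq C$ such that every closed point outside $\Sigma$ lies under a prime divisor of $V$ that is horizontal for both $M_x$ and $M_y$. The characters in $H(M_{x/y})$ that are unramified outside $\Sigma$ form a finite-dimensional space, and the characters $\cl{x/y-c}$ are linearly independent. So by \ref{D3}, for all but finitely many $c$, the character $\cl{x/y-c}$ is ramified at a prime divisor $D$ that is horizontal for $M_x$ and $M_y$. Fix such $c\neq0$ and $D$.

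All characters in $H(M_x)$ and $H(M_y)$ are unramified at $D$. Hence $\cl{x-cy}=\cl{x/y-c}+\cl y$ is ramified at $D$. For $a\in\kappa$ put $z=(x-a)/(cy-a)$. Both characters
$$\cl{z-1}=\cl{x-cy}-\cl{cy-a},\qquad\cl z=\cl{x-a}-\cl{cy-a}$$
lie in $H(M_z)$. The first is ramified at $D$, so $D$ is vertical for $M_z$. The second is unramified at $D$, so it vanishes on $Z_D$ by \ref{D3}. Thus $\cl{x-a}$ and $\cl{cy-a}$ agree on $Z_D$, for every $a$.

The chosen extension of the valuation of $D$ to $\ov K$ is trivial on $F_x$ and $F_y$. It therefore defines $k$-embeddings $i_x$ and $i_y$ of these fields into its residue field $\ov{k(D)}$. They are compatible with the surjection $Z_D\to U_{k(D)}$, so
$$i_x\cl{x-a}=i_y\cl{cy-a}\quad\text{in }H\bigl(\ov{k(D)}\bigr).$$
These characters are nonzero. By Lemma~\ref{lem-pencils}(a) we have $i_x(F_x)=i_y(F_y)$, and we take $\theta_c=i_y^{-1}\circ i_x$.
\end{proof}

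\begin{prop}\label{prop-sigma}
There are $r\in\bQ_\ell^\times$ and a field embedding $\rho\colon\kappa\to k$ such that for every $x\in\ov L\setminus\kappa$ there is a unique $\sigma(x)\in\ov K\setminus k$ with
\begin{equation}\label{eq-sigma}
\cl{x-a}=r\,[\sigma(x)-\rho(a)]\qquad\text{for all }a\in\kappa.
\end{equation}
It lies in $F_x$.
\end{prop}

\begin{proof}
Given $x$, choose $y$ with $F_y\neq F_x$. For $b\in\kappa$, apply Lemma~\ref{lem-lines} to $x-b$ and $y$. Since $\cl{cy-a}=\cl{y-a/c}$, the automorphism $\theta_{c'}^{-1}\circ\theta_c$ of $F_x$ sends
$$\cl{x-b-a}\longmapsto\cl{x-b-ac'/c}.$$
As $c$ and $c'$ run through a cofinite subset of $\kappa^\times$, the ratio $c'/c$ takes every value in $\kappa^\times$. So every affine map fixing $b$ is realised on the family $(\cl{x-a})_a$ by an element of $G_{F_x|k}$. For varying $b$ these maps generate $\Aff(\kappa)$. By Lemma~\ref{lem-finite} and Proposition~\ref{prop-coordinate}, there is a triple $(X_x,r_x,\rho_x)$ with $X_x\in F_x\setminus k$ and
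$$\cl{x-a}=r_x\,[X_x-\rho_x(a)].$$
We may replace it by its twist $(X_x^q,\,r_x/q,\,\rho_x^q)$ for any power $q$ of the characteristic.

Now let $F_x\neq F_y$, and take $\theta_c$ from Lemma~\ref{lem-lines} for $x$ and $y$. Then
$$r_x\,[\theta_c(X_x)-\rho_x(a)]=\cl{cy-a}=r_y\,[\rho_y(c)X_y-\rho_y(a)].$$
For $a=0,1$, Lemma~\ref{lem-unique} shows that $q=r_x/r_y$ is a power of the characteristic and $\rho_y(c)X_y=\theta_c(X_x)^q$. The remaining $a$ then give $\rho_y=\rho_x^q$. So $(r_x,\rho_x)$ and $(r_y,\rho_y)$ agree up to a twist. The same holds if $F_x=F_y$, by comparing both with an element of a different pencil. After twisting, all pairs $(r_x,\rho_x)$ are equal to one pair $(r,\rho)$, and we put $\sigma(x)=X_x$. Uniqueness follows from Lemma~\ref{lem-unique}.
\end{proof}

Extend $\sigma$ to $\ov L$ by $\sigma|_\kappa=\rho$. The uniqueness in Proposition~\ref{prop-sigma} gives
\begin{equation}\label{eq-affine}
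\sigma(cx+b)=\rho(c)\sigma(x)+\rho(b)\qquad(x\in\ov L,\ b,c\in\kappa).
\end{equation}

\begin{lem}\label{lem-field}
The map $\sigma\colon\ov L\to\ov K$ is a field embedding.
\end{lem}

\begin{proof}
We claim that $\sigma(x/y)=\sigma(x)/\sigma(y)$ for all $x,y\notin\kappa$. Put $X=\sigma(x)$ and $Y=\sigma(y)$.

Suppose first that $F_x\neq F_y$, so that $X$ and $Y$ are algebraically independent over $k$. By \eqref{eq-sigma} and \ref{H2}, there are $e,e'\in k^\times$ with
$$\sigma\Bigl(\frac xy\Bigr)=e\,\frac XY,\qquad\sigma\Bigl(\frac{x-1}{y-1}\Bigr)=e'\,\frac{X-1}{Y-1}.$$
We compute $\cl{x-y}$ from the two factorisations
$$x-y=y\,\Bigl(\frac xy-1\Bigr)=(y-1)\Bigl(\frac{x-1}{y-1}-1\Bigr)$$
and obtain $[eX-Y]=[e'(X-1)-(Y-1)]$. The two functions are thus proportional over $k$. Comparing the coefficients of $Y$, $1$ and $X$ gives $e'=1$ and $e=1$, as claimed.

Suppose next that $F_x=F_y$. If $x/y\in\kappa$, the claim follows from \eqref{eq-affine}. Otherwise $F_{x/y}=F_x$. Choose $z$ with $F_z\neq F_x$. Then $F_{x/z}\neq F_{y/z}$, since equality would give $F_{x/y}=F_{x/z}\neq F_x$. Three applications of the first case yield
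$$\sigma(x/y)=\sigma(x/z)/\sigma(y/z)=X/Y.$$

Given $v,v'\in\ov L^\times$, choose $y$ such that none of $y$, $v'y$, $vv'y$ lies in $\kappa$. The claim gives
$$\sigma(vv')=\frac{\sigma(vv'y)}{\sigma(v'y)}\cdot\frac{\sigma(v'y)}{\sigma(y)}=\sigma(v)\sigma(v').$$
So $\sigma$ is multiplicative. Since $\sigma(v+1)=\sigma(v)+1$ by \eqref{eq-affine}, it is also additive.
\end{proof}

Finally let $g\in U_K$, for the original field $K$, and let $x\in\ov L\setminus\kappa$. By \ref{H3},
$$\cl{\varphi(g)x-a}=g\cl{x-a}=r\,[g\sigma(x)-\rho(a)]\qquad\text{for all }a\in\kappa.$$
The uniqueness in Proposition~\ref{prop-sigma} gives $\sigma(\varphi(g)x)=g\sigma(x)$. The same equality is clear for $x\in\kappa$. Hence $\sigma$ induces $\varphi$. This proves Theorem~\ref{thm-B}, and with it Theorems~\ref{thm-two-fields} and~\ref{thm-A}. \qed

\end{document}
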